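\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\id}{\mathrm{id}}
\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bB{\mathbb{B}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cB{\mathcal{B}}

\begin{document}

\title[Horseshoes and optimal regularity]{Horseshoes for hyperbolic measures:\\ the optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity needed for Katok's horseshoe theorem. Consider diffeomorphisms whose derivative has H\"older exponent $a(s)$ at scale $e^{-s}$, with $a$ nonincreasing. The theorem holds in this class if and only if $a(1)+a(e)+a(e^e)+\cdots=\infty$. When the series converges, the class contains a minimal area-preserving diffeomorphism of the two-torus with positive topological entropy. In particular, Katok's theorem fails for $C^1$ surface diffeomorphisms.
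\end{abstract}

\keywords{Pesin theory, horseshoes, modulus of continuity, minimal diffeomorphisms, entropy, pressure}
\subjclass[2020]{37D25, 37C05, 37B40, 37E30}
\maketitle

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed Riemannian manifold $M$. A \emph{basic} set is a compact, invariant, locally maximal hyperbolic set. An ergodic measure is \emph{hyperbolic} if its Lyapunov exponents are nonzero and both signs occur. We write $\cM(f|_\Gamma)$ for the invariant Borel probability measures on $\Gamma$, and $h(f|_\Gamma)$ and $P(\varphi,f|_\Gamma)$ for topological entropy and pressure.

Let $a\colon[1,\infty)\to(0,1]$ be nonincreasing. We say that the $C^1$ diffeomorphism $f$ is of \emph{class $C^{1+a(\cdot)}$} if, in the charts of a finite atlas and for some $C>0$,
\begin{equation}\label{e:class}
 \lVert df_x-df_y\rVert\le Ce^{-s\,a(s)}\quad\text{whenever }s\ge1\text{ and }\lVert x-y\rVert\le e^{-s}.
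\end{equation}
Since $(s-c)a(s-c)\ge s\,a(s)-c$ for $0\le c\le s-1$, the choice of smooth charts is irrelevant. Constant functions $a$ give the classes $C^{1+\alpha}$. Put $T_0=1$ and $T_{n+1}=e^{T_n}$. We distinguish two cases:
\begin{itemize}
\item[(D)] $\sum_n a(T_n)=\infty$;\smallskip
\item[(C)] $\sum_n a(T_n)<\infty$.
\end{itemize}
For example, let $\log^*s$ be the least $n\ge1$ with $s\le T_n$. Then $a(s)=(\log^*s)^{-p}$ satisfies (D) for $0\le p\le1$ and (C) for $p>1$. So (D) allows derivatives which are not H\"older continuous for any exponent.

\begin{theorem}\label{t:1}
Assume \textup{(D)}. Let $f$ be of class $C^{1+a(\cdot)}$ and let $\mu$ be a hyperbolic ergodic measure with $h_\mu(f)>0$. Let $h\in(0,h_\mu(f)]$ and $r>0$, and let $\Phi\subset C^0(M)$ be compact. Then there are $\Gamma\subset M$ and $m\ge1$ such that, with $\widehat\Gamma=\Gamma\cup f(\Gamma)\cup\dots\cup f^{m-1}(\Gamma)$,
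\begin{itemize}
\item[i)] $\Gamma$ is basic for $f^m$, and $f^m|_\Gamma$ is conjugate to a full shift;
\item[ii)] $\widehat\Gamma$ lies in the $r$-neighborhood of $\supp\mu$;
\item[iii)] $d(\nu,\mu)<r$ for all $\nu\in\cM(f|_{\widehat\Gamma})$, where $d$ is a given metric for the weak$*$ topology;
\item[iv)] $\lvert h(f|_{\widehat\Gamma})-h\rvert<r$;
\item[v)] $\lvert P(\varphi,f|_{\widehat\Gamma})-h-\int\varphi\,d\mu\rvert<r$ for all $\varphi\in\Phi$;
\item[vi)] the Lyapunov exponents of every ergodic $\nu\in\cM(f|_{\widehat\Gamma})$, listed with multiplicity, differ from those of $\mu$ by less than $r$, and for all $z\in\Gamma$
\[
 \Big\lvert\frac1m\log\lvert\Jac df^m_{|E^u_z}\rvert-\int\log\lvert\Jac df_{|E^u}\rvert\,d\mu\Big\rvert<r.
\]
\end{itemize}
\end{theorem}

For $C^{1+\alpha}$ diffeomorphisms this goes back to Katok~\cite{Kat} and to Katok and Mendoza~\cite[Supplement]{KH}. The list of properties follows Gelfert~\cite[Theorem 1]{Gel}, who assumes either $C^{1+\alpha}$ regularity or $C^1$ regularity together with a dominated splitting. (In v) we fix the potentials beforehand, as multiplying $\varphi$ by large constants shows that one horseshoe cannot serve all of them.) All exponents were controlled by Avila, Crovisier, and Wilkinson~\cite[Theorem 3.3]{ACW} in the first setting, and by Wang, Zou, and Cao~\cite{WZC} when the Oseledets splitting is dominated. Without domination, horseshoes have been obtained for $C^1$ generic diffeomorphisms by Buzzi, Crovisier, and Fisher~\cite{BCF}, and on surfaces after a perturbation by Wu and Liu~\cite{WL}.

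Our proof follows Katok's scheme of concatenating recurrent orbit segments. The new point is the choice of the scale and of the length of the segments (Lemma~\ref{l:window}). For $C^2$ conservative surface diffeomorphisms, closing arguments based on finite orbit segments appear in~\cite{AFLXZ}, and towers of exponentials appear in the effective horseshoe theorem of Fayad and Zhang~\cite{FZ}.

\smallskip
The second result shows that (D) cannot be weakened.

\begin{theorem}\label{t:2}
Assume \textup{(C)}. There is an area-preserving diffeomorphism of $\bT^2$ of class $C^{1+a(\cdot)}$ which is minimal and has positive topological entropy. It is a $C^1$ limit of smooth conjugates of a translation.
\end{theorem}

Thus domination cannot be removed from the $C^1$ case of~\cite{Gel}. This is so even on surfaces, and even if $df$ has modulus of continuity $t^{1/\log\cdots\log(1/t)}$ with any fixed number of logarithms.

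Pugh~\cite{Pug} and Bonatti, Crovisier, and Shinohara~\cite{BCS} showed that the stable manifold theorem fails in class $C^1$, with examples in dimension at least three. Herman asked whether positive entropy is compatible with minimality~\cite[p.~141]{Kat} and gave an analytic example in dimension four~\cite{Her}. Rees~\cite{Ree} found a minimal homeomorphism of $\bT^2$ with positive entropy. B\'eguin, Crovisier, and Le Roux~\cite[Section 1.2]{BCL} asked for the best regularity of such a map, in particular whether it can be H\"older or $C^1$. Theorems~\ref{t:1} and~\ref{t:2} answer this question. We do not treat its strictly ergodic variant. Theorem~\ref{t:2} also shows that entropy is not lower semicontinuous for $C^1$ surface diffeomorphisms, a problem recorded in~\cite{Buz}.

The construction uses successive conjugations along towers of a rotation, as in Anosov and Katok~\cite{AK} and in~\cite{Ree,BCL}. It also uses Newhouse's idea~\cite{New} of producing a horseshoe with many branches by a small oscillating perturbation. Minimality is obtained in the spirit of Furstenberg's skew products~\cite{Fur}.

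\begin{corollary*}
Fix an integer $k\ge2$. Each of the following statements about diffeomorphisms of class $C^{1+a(\cdot)}$ is equivalent to \textup{(D)}.
\begin{itemize}
\item[1.] The conclusion of Theorem~\ref{t:1} holds on all closed $k$-manifolds.
\item[2.] On closed surfaces, positive entropy implies that there is a periodic point.
\item[3.] On closed surfaces, topological entropy is lower semicontinuous in the $C^1$ topology.
\end{itemize}
\end{corollary*}

Section~\ref{s:2} contains the tools for Theorem~\ref{t:1} (Sections~\ref{s:red}--\ref{s:rec}) and for Theorem~\ref{t:2} (Sections~\ref{s:reg}--\ref{s:shear}). The notation of these two parts is independent. The proofs are in Section~\ref{s:3}.

\section{Preliminaries}\label{s:2}

\subsection{Oseledets--Pesin reduction}\label{s:red}

Let $\mu$ be hyperbolic and ergodic, with exponents $\chi_1<\dots<\chi_p$ of multiplicities $k_1,\dots,k_p$. Let $\gamma\in(0,1/4)$ be such that $10\gamma$ is smaller than all $\lvert\chi_j\rvert$ and all $\chi_{j+1}-\chi_j$. Call a matrix \emph{$\gamma$-reduced} if it is block diagonal, with blocks of sizes $k_1,\dots,k_p$, and the singular values of the $j$th block lie in $[e^{\chi_j-\gamma},e^{\chi_j+\gamma}]$.

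We use the reduction theorem and the tempering kernel lemma~\cite[Theorem S.2.10 and Lemma S.2.12]{KH}. They concern only the derivative cocycle and so apply in class $C^1$. They give, on an invariant set of full measure, measurable linear isomorphisms $C(x)\colon\bR^{\dim M}\to T_xM$ and a finite measurable function $\zeta\ge0$ such that $A(x)=C(fx)^{-1}df_x\,C(x)$ is $\gamma$-reduced and
\begin{equation}\label{e:temp}
 \lVert C(x)^{\pm1}\rVert\le e^{\zeta(x)},\qquad \lvert\zeta(fx)-\zeta(x)\rvert\le1.
\end{equation}

\subsection{Slow growth on long time intervals}

Hypothesis (D) is used only in the next lemma.

\begin{lemma}\label{l:window}
Assume \textup{(D)} and let $\delta\in(0,1)$. There are arbitrarily large $D$ such that, with $N=\exp\exp D$ and $\alpha=a(N)$, we have $\alpha\ge1/D$ and the set
\[
 \Gamma_H=\{x\colon \zeta(f^kx)\le D+\delta\alpha\lvert k\rvert\text{ for all }\lvert k\rvert\le N\}
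\]
has measure at least $1-3\delta$.
\end{lemma}

\begin{proof}
The numbers $b_n=1/T_n+\mu\{T_n-1\le\zeta\le T_{n+3}\}$ are summable, because the intervals $[T_n-1,T_{n+3}]$ have bounded overlap. By (D), we have $b_n\le\delta^2a(T_{n+2})$ for infinitely many $n$. Take $D=T_n$ for such an $n$, so large that $\mu\{\zeta>D\}\le\delta$. Then $N=T_{n+2}$ and $\alpha\ge1/D$.

Let $\xi=\min\{\max\{\zeta,D\},D+N\}$ and $g=\lvert\xi\circ f-\xi\rvert$. By~\eqref{e:temp}, $g\le1$, and $g$ vanishes unless $D-1\le\zeta\le D+N+1$. Hence $\int g\,d\mu\le b_n\le\delta^2\alpha$.

Suppose that $\zeta(x)\le D$ and $\zeta(f^kx)>D+\delta\alpha k$ for some $0<k\le N$. Since $\delta\alpha k<N$,
\[
 \sum_{i=0}^{k-1}g(f^ix)\ge\xi(f^kx)-\xi(x)>\delta\alpha k.
\]
By the maximal ergodic inequality, the set of such $x$ has measure at most $(\delta\alpha)^{-1}\int g\,d\mu\le\delta$. The same argument for $f^{-1}$ deals with negative $k$.
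\end{proof}

\subsection{Sequences of hyperbolic maps}

The following facts are standard. Let $\bB$ be the closed unit ball of $\bR^{\dim M}$.

\begin{lemma}\label{l:shadow}
There is $\kappa>0$ with the following property. Let each $F_k\colon\bB\to\bR^{\dim M}$, $k\in\bZ$, be $\kappa$-close in the $C^1$ norm to a $2\gamma$-reduced matrix $A_k$.
\begin{itemize}
\item[1.] Exactly one sequence $v_k\in\bB$ satisfies $F_k(v_k)=v_{k+1}$ for all $k$, and it has $\lVert v_k\rVert\le1/2$.
\item[2.] The matrices $L_k=dF_k(v_k)$ have invariant sequences of subspaces $E^{\ge j}_k$ and $E^{\le j}_k$, of dimensions $k_j+\dots+k_p$ and $k_1+\dots+k_j$, such that for $n\ge1$
\begin{align*}
 \lVert L_{k+n-1}\cdots L_kv\rVert&\ge\tfrac12e^{n(\chi_j-3\gamma)}\lVert v\rVert\quad\text{for }v\in E_k^{\ge j},\\
 \lVert L_{k+n-1}\cdots L_kv\rVert&\le2e^{n(\chi_j+3\gamma)}\lVert v\rVert\quad\text{for }v\in E_k^{\le j}.
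\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\mathcal L(v)_k=v_{k+1}-A_kv_k$ on bounded sequences is invertible. Summing geometric series over the past in the contracting blocks and over the future in the expanding ones gives $\lVert\mathcal L^{-1}\rVert\le2/(1-e^{-\gamma})$. For small $\kappa$, the map $v\mapsto\mathcal L^{-1}\big((F_k(v_k)-A_kv_k)_k\big)$ is therefore a contraction of the unit ball of $\ell^\infty$ into the ball of radius $1/2$. This proves 1.

Write $v=(v^-,v^+)$, where $v^+$ consists of the blocks $j,\dots,p$. For small $\kappa$, each $L_k$ preserves the cone $\lVert v^-\rVert\le\lVert v^+\rVert$ and multiplies $\lVert v^+\rVert$ by at least $e^{\chi_j-3\gamma}$ on it. Let $E_0^{\ge j}$ be a limit point of the subspaces $L_{-1}\cdots L_{-n}\{v^-=0\}$. All its forward and backward images lie in the cone, which gives the first estimate. The second follows in the same way from the inverse matrices.
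\end{proof}

\subsection{Uniform averages, entropy, and recurrence}\label{s:rec}

Let $B_n(x,\varepsilon)$ be the set of $y$ with $d(f^kx,f^ky)\le\varepsilon$ for $0\le k<n$. By the Brin--Katok theorem~\cite{BK}, $\lim_{\varepsilon\to0}\liminf_n-\frac1n\log\mu(B_n(x,\varepsilon))=h_\mu(f)$ almost everywhere. Together with Birkhoff's theorem this gives the next lemma.

\begin{lemma}\label{l:unif}
Let $\Phi_0\subset C^0(M)$ be finite. For every small $\varepsilon>0$ there are $n_0$ and $\Gamma_B\subset\supp\mu$ with $\mu(\Gamma_B)>3/4$ such that for $x\in\Gamma_B$, $n\ge n_0$, and $\varphi\in\Phi_0$
\[
 \mu(B_n(x,\varepsilon))\le e^{-n(h_\mu(f)-\gamma)},\qquad
 \Big\lvert\frac1n\sum_{k=0}^{n-1}\varphi(f^kx)-\int\varphi\,d\mu\Big\rvert\le\gamma.
\]
\end{lemma}

We also need an explicit bound on return times.

\begin{lemma}\label{l:rec}
If $K\ge1$ is an integer and $\mu(B)\ge1/K$, then $\mu(B\cap f^{-m}B)\ge1/(2K^2)$ for some $m\in[K,2K^2]$.
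\end{lemma}

\begin{proof}
The sets $B_i=f^{-iK}B$, $0\le i<2K$, satisfy $1\ge\mu(\bigcup B_i)\ge2-\sum_{i<j}\mu(B_i\cap B_j)$. The sum has fewer than $2K^2$ terms.
\end{proof}

\subsection{A regularity criterion}\label{s:reg}

For the rest of Section~\ref{s:2} assume (C), so that $a(s)\to0$. Put $a^*(v)=\sup_{1\le s\le v}s\,a(s)$. Then
\begin{equation}\label{e:astar}
 a^*(v)\le\sqrt v+v\,a(\sqrt v)=o(v).
\end{equation}
On continuous matrix-valued functions on $\bT^2=\bR^2/\bZ^2$ we use the complete, submultiplicative norm
\[
 \lVert B\rVert_a=\sup\lVert B\rVert+\sup\big\{e^{s\,a(s)}\lVert B(z)-B(z')\rVert\colon s\ge1,\ d(z,z')\le e^{-s}\big\}.
\]

\begin{lemma}\label{l:interp}
If $\sup\lVert B\rVert\le e^{-u}$ and $\Lip B\le e^v$, where $v\ge1$ and $a(4v)\le1/2$, then $\lVert B\rVert_a\le3e^{a^*(4v)-u}+e^{-v}$.
\end{lemma}

\begin{proof}
The expression in braces is at most $2e^{a^*(4v)-u}$ if $s\le4v$, and at most $e^{s/2}e^{v-s}\le e^{-v}$ if $s\ge4v$.
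\end{proof}

\subsection{A rotation and its towers}\label{s:rot}

Fix a large integer $\ell_1$. Below, $C$ denotes absolute constants, and inequalities between parameters hold for all $n\ge1$ once $\ell_1$ is large enough. Put $q_{-1}=0$, $q_0=1$, $\beta_1=20\ell_1$, and for $n\ge1$
\begin{gather*}
 b_n=10^{2\ell_n},\qquad q_n=b_nq_{n-1}+q_{n-2},\\
 \ell_{n+1}=\lceil\sqrt{q_n}\rceil,\qquad \beta_{n+1}=20\ell_{n+1}+\lceil a^*(28q_n)\rceil.
\end{gather*}
Then $\sqrt{q_{n+1}}\ge\exp\sqrt{q_n}$, so $\sqrt{q_1}\ge T_{j+1}$ implies $\sqrt{q_n}\ge T_{j+n}$ for all $n$. By~\eqref{e:astar}, $\beta_{n+1}/q_n\le C(q_n^{-1/2}+a(\sqrt{q_n}))$. Hence (C) allows us to choose $\ell_1$ so that
\begin{equation}\label{e:sum}
 \sum_{n\ge1}\Big(\frac6{\ell_n}+\frac{3\beta_{n+1}}{q_n}\Big)<\frac14.
\end{equation}
We also have
\begin{equation}\label{e:sizes}
 q_{n-1}\le\ell_n^2,\qquad\beta_n\le\ell_n^2,\qquad\ell_{n+1}\ge10^{\ell_n}.
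\end{equation}

Let $\omega$ have the continued fraction $[0;b_1,b_2,\dots]$, with convergents $p_n/q_n$. Put $\eta_n=q_n\omega-p_n$ and $\lambda_n=\lvert\eta_{n-1}\rvert$. Recall that
\[
 \frac1{2q_n}<\lambda_n<\frac1{q_n},\qquad \lambda_n=b_{n+1}\lambda_{n+1}+\lambda_{n+2},
\]
and that for an arc $I\subset\bT$ of length $\lambda_n$ the arcs $I+t\omega$, $0\le t<q_n$, have disjoint interiors. Note that $10^{-3\ell_n}\le\lambda_n\le10^{-2\ell_n}$. Our translation is
\[
 R(x,y)=(x,y+\omega).
\]

We choose closed arcs $I_n$ of length $\lambda_n$, the first one arbitrarily. Let $I_n(j)$ be the concentric closed arc of length $(1-j/\ell_n)\lambda_n$, and put $J_n=I_n(4)$. Let $I_{n+1}\subset J_n$ be the arc which shares an endpoint with $J_n$ and satisfies $I_{n+1}+\eta_n\subset J_n$. Then
\begin{equation}\label{e:pass}
 I_{n+1}+pq_n\omega=I_{n+1}+p\eta_n\subset J_n\quad\text{for }0\le p\le(1-4/\ell_n)b_{n+1}-1.
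\end{equation}
Let $Q_n$ be the square centered on $\{x=0\}$ whose projection to the $y$-axis is $I_n(3)$. On $Q_n$ we use Euclidean coordinates with origin at its center. These leave $x$ unchanged.

Let $L^t=\diag(10^t,10^{-t})$. Let $\Theta_n^t$ be the flow, supported in the interior of $Q_n$, of the Hamiltonian $(\log10)\,xy\,\chi(x/\lambda_n)\chi(y/\lambda_n)$. The cut-off $\chi$ is chosen with $\lvert\chi^{(j)}\rvert\le C\ell_n^j$ for $j\le3$, and so that the generators of $\Theta_n^t$ and $L^t$ agree on the concentric square of side $\lvert J_n\rvert$. The first two derivatives of the generator are bounded by $C\ell_n^2$ and $C\ell_n^3/\lambda_n$. Hence
\begin{equation}\label{e:slow}
 \lVert d\Theta_n^t-\id\rVert\le10^{-\ell_n/2},\quad\lVert d^2\Theta_n^t\rVert\le10^{3\ell_n}\qquad\text{if }\lvert t\rvert\le\ell_n^210^{-\ell_n}.
\end{equation}

Finally, choose a smooth $u_n\colon\bT\to[0,1]$ which is supported in $I_n(1)\setminus I_n(2)$, takes the value $1$ in both components of that set, and has its first three derivatives bounded by $10^{10\ell_n}$. Put
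\[
 W_n(x,y)=\Big(x+\sum_{t=0}^{q_n-1}u_n(y-t\omega),\,y\Big).
\]
This map is the identity on $\bT\times(I_n(3)+t\omega)$ for $0\le t<q_n$. Moreover,
\begin{equation}\label{e:twist}
 W_nRW_n^{-1}R^{-1}(x,y)=(x+u_n(y)-u_n(y-\eta_n),\,y).
\end{equation}
Since $\lvert\eta_n\rvert\le10^{-20\ell_n}$, the map~\eqref{e:twist} is supported in the interior of $\bT\times I_n$ and satisfies both derivative bounds in~\eqref{e:slow}. The maps $W_n$ serve only to obtain minimality.

\subsection{A horseshoe made of shears}\label{s:shear}

Let $X$ be the set of numbers $\xi=\sum_{j\ge1}\xi_j10^{-j}$ with digits $\xi_j\in\{0,1\}$. Fix $n$ and an integer $m\ge2$, and write
\[
 \ell=\ell_n,\qquad\beta=\beta_n,\qquad c=10^{-m},\qquad Y=10^{-4\ell}.
\]
Let $X_m\subset X$ consist of the points with $m$-periodic digits. They are at least $8c/9$ apart.

Fix once and for all a smooth Hamiltonian flow $\Psi^t$, supported in $(-2/5,2/5)^2$, whose generator is $(u,v)\mapsto(0,u)$ on $[-1/3,1/3]^2$. Put
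\[
 \Lambda_*(u,v)=(Yv,Yu),\qquad\Lambda_w(u,v)=(10^{-2\beta}(w+cu),Yv)\quad\text{for }w\in X_m.
\]
The rectangles $\Pi_w=\Lambda_w([-2/5,2/5]^2)$ have disjoint projections to the $x$-axis. With $\theta=(1-c)10^{4\ell-\beta}$, define
\[
 S^t=\Lambda_*\Psi^{t10^{-\beta}}\Lambda_*^{-1},\qquad V=\prod_{w\in X_m}\Lambda_w\Psi^\theta\Lambda_w^{-1},\qquad F=S^1VS^{-c}.
\]
These maps preserve area and are supported in $[-Y,Y]^2\subset Q_n$.

\begin{lemma}\label{l:model}
Let $N\ge1$, $d=3\beta+mN$, $\xi\in10^{-3\beta}X$, and
\[
 Z=\{(x,y)\in\bR^2\colon\lvert x-\xi\rvert\le10^{-d-2},\ \lvert y\rvert\le1/6\}.
\]
Let $w_i\in X_m$ begin with the digits $\xi_{3\beta+im+1},\dots,\xi_{3\beta+im+m}$.
\begin{itemize}
\item[1.] For $0\le i<N$, the sets $F^iL^\beta Z$, $S^{-c}F^iL^\beta Z$, and $VS^{-c}F^iL^\beta Z$ lie in $\Pi_{w_i}$.
\item[2.] The map $F^NL^\beta$ is affine on $Z$. Its linear part is $UL^d$, where $U$ does not depend on $\xi$ and $\lVert U^{\pm1}\rVert\le10^{4\beta}$.
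\end{itemize}
\end{lemma}

\begin{proof}
Use the coordinates $(\bar x,\bar y)=(10^{2\beta}x,10^\beta y)$. For $\lvert\bar x\rvert,\lvert\bar y\rvert,\lvert t\rvert\le1$ we have $S^t(\bar x,\bar y)=(\bar x+t\bar y,\bar y)$. If also $\lvert\bar x-w\rvert\le c/3$ with $w\in X_m$, then $V(\bar x,\bar y)=(\bar x,\bar y+(1-c)(\bar x-w)/c)$.

Let $\Pi_w'=\{\lvert\bar x-w\rvert\le c/6,\ \lvert\bar y\rvert\le1/6\}$. This rectangle and its images under $S^{-c}$ and $VS^{-c}$ lie in $\Pi_w$. On $\Pi'_w$ we have
\[
 F(\bar x,\bar y)=\Big(w+\frac{\bar x-w}c,\ c\bar y+(1-c)\frac{\bar x-w}c\Big),
\]
and the second coordinate again has modulus at most $1/6$.

Let $\xi^{(i)}\in X$ be the fractional part of $10^{3\beta+im}\xi$. Then $\xi^{(i)}-w_i=c(\xi^{(i+1)}-w_i)$, and so $\lvert\xi^{(i)}-w_i\rvert\le c/9$. By induction on $i\le N$,
\[
 F^iL^\beta Z\subset\{\lvert\bar x-\xi^{(i)}\rvert\le c^{N-i}/100,\ \lvert\bar y\rvert\le1/6\},
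\]
because for $i<N$ the right-hand side lies in $\Pi'_{w_i}$. This proves 1 and shows that $F^NL^\beta$ is affine on $Z$.

In the barred coordinates, the linear part of $F^N$ is $\left(\begin{smallmatrix}1&0\\ \rho&1\end{smallmatrix}\right)L^{mN}$ with $\rho=(1-c)(1+c^2+\dots+c^{2N-2})\le1$. In the original coordinates this gives $U=\left(\begin{smallmatrix}1&0\\10^\beta\rho&1\end{smallmatrix}\right)L^{-2\beta}$, which proves 2.
\end{proof}

\section{Proofs}\label{s:3}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Choose a finite set $\Phi_0\subset C^0(M)$ containing an $r/4$-net of $\Phi$, and $\gamma$ as in Section~\ref{s:red} with $\gamma<\min\{h/3,r/(10\dim M)\}$. We choose them so that
\begin{equation}\label{e:close}
 \Big\lvert\int\varphi\,d\nu-\int\varphi\,d\mu\Big\rvert\le2\gamma\quad\text{for all }\varphi\in\Phi_0
\end{equation}
implies $d(\nu,\mu)<r$. Take $\varepsilon<r$, $\Gamma_B$, and $n_0$ from Lemma~\ref{l:unif}, with $\varepsilon$ so small that each $\varphi\in\Phi_0$ varies by at most $\gamma$ over distance $\varepsilon$. Then take $D,N,\alpha,\Gamma_H$ from Lemma~\ref{l:window} with $\delta=\gamma/3$, so that $\mu(\Gamma_H\cap\Gamma_B)\ge1/2$. We let $D$ be as large as needed. Implied constants do not depend on $D$. Put
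\[
 S=D^3,\qquad K=\lceil\exp D^4\rceil.
\]

\emph{Recurrent segments.} Cover $M$ by finitely many compact coordinate patches. For $x\in\Gamma_H$, the pair $(x,C(x))$ has coordinates of size $O(e^D)$. Cutting the range of these coordinates into cubes of side $e^{-2S}$ divides $\Gamma_H\cap\Gamma_B$ into $\exp O(D^3)\le K/2$ measurable pieces. One piece, $B$, has $\mu(B)\ge1/K$.

Let $m\in[K,2K^2]$ be given by Lemma~\ref{l:rec}. Then $m\ge n_0$ and $S+m\le N$. By Lemma~\ref{l:unif}, a maximal $(m,\varepsilon)$-separated subset of $B\cap f^{-m}B$ has at least
\[
 e^{m(h_\mu(f)-\gamma)}/(2K^2)\ge e^{m(h_\mu(f)-2\gamma)}
\]
points. Let $E$ consist of $\lceil e^{m(h-2\gamma)}\rceil$ of them.

\emph{Charts.} Let $x\in E$ and $0\le k\le m$, and put $\bar k=\min\{k,m-k\}$. As $x$ and $f^mx$ both lie in $\Gamma_H$, we have $\zeta(f^kx)\le D+\gamma\alpha\bar k/3$. Define
\[
 \psi_{x,k}(v)=\exp_{f^kx}\big(e^{-S-\gamma\bar k}C(f^kx)v\big).
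\]
The set $\psi_{x,k}(2\bB)$ lies within distance $e^{-s}$ of $f^kx$, where $s=S/2+2\gamma\bar k/3$. Since $s\le N$, we have $a(s)\ge\alpha$.

For $k<m$, the map $F_{x,k}=\psi_{x,k+1}^{-1}f\psi_{x,k}$ fixes $0$. Its derivative there is $A(f^kx)$ times a number in $[e^{-\gamma},e^\gamma]$, and so is $2\gamma$-reduced. By~\eqref{e:class}, \eqref{e:temp}, and $\alpha\ge1/D$, for $v\in2\bB$ we have
\[
 \lVert dF_{x,k}(v)-dF_{x,k}(0)\rVert=O\big(e^{2D+2\gamma\alpha\bar k/3}e^{-\alpha s}\big)=O\big(e^{2D-D^2/2}\big).
\]

Fix $x_*\in B$ and put $\psi_*(v)=\exp_{x_*}(e^{-S}C(x_*)v)$. The points $x$, $f^mx$, and $x_*$ all lie in $B$. So the coordinate changes between $\psi_*$ and $\psi_{x,0}$ or $\psi_{x,m}$ are $O(e^{2D-S})$-close to the identity in the $C^1$ norm on any fixed ball. We now replace $\psi_{x,0}$ and $\psi_{x,m}$ by $\psi_*$, for every $x\in E$. For large $D$, all the resulting maps $F_{x,k}$ satisfy the hypothesis of Lemma~\ref{l:shadow}.

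\emph{The horseshoe.} For $x\in E$ let
\[
 U_x=\bigcap_{k=0}^{m-1}f^{-k}\psi_{x,k}(\bB)\subset B_m(x,\varepsilon/3).
\]
These compact sets are disjoint, because $E$ is separated. Put
\[
 \Gamma=\bigcap_{i\in\bZ}f^{-im}\Big(\bigcup_{x\in E}U_x\Big).
\]
Given $(x_i)\in E^\bZ$, apply Lemma~\ref{l:shadow} to the sequence $F_{im+k}=F_{x_i,k}$. It shows that exactly one point $z$ satisfies $f^{im}z\in U_{x_i}$ for all $i$, and that $z$ is interior to $U_{x_0}$. So $\Gamma$ is locally maximal for $f^m$. The itinerary map $\Gamma\to E^\bZ$ is a continuous bijection and hence a conjugacy with the full shift.

Transport the subspaces of Lemma~\ref{l:shadow} to $\Gamma$ by $d\psi_*$. This costs a factor $O(e^{2D})$ in the estimates, while $m\ge K$. So for $n\ge1$ the map $df^{nm}$ multiplies lengths by at least $e^{nm(\chi_j-4\gamma)}$ on $E^{\ge j}$, and by at most $e^{nm(\chi_j+4\gamma)}$ on $E^{\le j}$. In particular $\Gamma$ is hyperbolic, which completes i). The assertion about exponents in vi) also follows.

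If $\chi_j>0$, then $E^{\ge j}\subset E^u$, and $E^{\le j}\cap E^u$ has codimension at most $k_{j+1}+\dots+k_p$ in $E^u$. By the min-max principle, the singular values of $df^m_{|E^u}$ agree up to factors $e^{\pm4\gamma m}$ with the numbers $e^{m\chi_j}$, $\chi_j>0$, taken $k_j$ times each. This completes vi).

Every orbit in $\widehat\Gamma$ follows a concatenation of segments $(x,\dots,f^{m-1}x)$, $x\in E\subset\Gamma_B$, within distance $\varepsilon$. This gives ii). It also gives~\eqref{e:close} for all $\nu\in\cM(f|_{\widehat\Gamma})$, and hence iii). Next,
\[
 h(f|_{\widehat\Gamma})=\frac1m\log\card E\in[h-2\gamma,h],
\]
which is iv). Finally, $\lvert\int\varphi\,d\nu-\int\varphi\,d\mu\rvert\le r/2+2\gamma$ for $\varphi\in\Phi$ and $\nu\in\cM(f|_{\widehat\Gamma})$. So v) follows from the variational principle $P(\varphi,f|_{\widehat\Gamma})=\sup_\nu(h_\nu(f)+\int\varphi\,d\nu)$; see~\cite{Wal}.
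\end{proof}

The map in Theorem~\ref{t:2} will be a limit of maps $f_n=H_nRH_n^{-1}$. We first describe the mechanism. Along the $n$th tower, $f_n$ stretches thin vertical strips and then undoes the stretching. Meanwhile the itinerary of a strip reveals many digits of its horizontal position. A tiny shear at the moment of greatest stretching is a huge shear when seen from the base of the tower. This lets us turn one passage through the tower into the horseshoe map $F$. Along the next tower we apply $F$ many times and then undo it. We rescale before the way back, so that it reveals different digits from the way out. Without this rescaling, half of the entropy would be lost at each stage.

\begin{proof}[Proof of Theorem~\ref{t:2}]
\emph{Step 1: The inductive statement.}
At stage $n$ we choose smooth area-preserving maps $\phi_t$, $0\le t<q_n$, supported in the interior of $Q_n$, with $\phi_0=\id$. Let $h_n$ equal $R^t\phi_tR^{-t}$ on $R^tQ_n$ and the identity elsewhere. Put
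\[
 H_0=\id,\qquad H_n=H_{n-1}W_nh_n,\qquad f_n=H_nRH_n^{-1}.
\]
Since $I_n\subset J_{n-1}$, we have for any such choices
\begin{gather}
 H_n=W_n\ \text{ on }\bT\times I_n,\qquad H_n=\id\ \text{ on }\bT\times J_n,\label{e:base}\\
 H_nR^t=H_{n-1}R^t\phi_t\ \text{ on }Q_n\quad\text{for }0\le t<q_n.\label{e:floor}
\end{gather}

We also choose positive integers $d_n$, $s_n$, and $\tau_n<q_n$, and a set of integers $\cR_n\subset(3\beta_n,d_n]$. Call $\xi$ \emph{$n$-admissible} if $\xi\in10^{-3\beta_n}X$. For such $\xi$ put
\[
 Z_n(\xi)=[\xi-10^{-d_n-2},\xi+10^{-d_n-2}]\times J_n\subset Q_n.
\]
We require the following.
\begin{itemize}
\item[(P1)] On each $Z_n(\xi)$ the map $H_nR^{\tau_n}$ is affine, with linear part $U_nL^{d_n}$, where $\lVert U_n^{\pm1}\rVert\le10^{4\beta_n}$.
\item[(P2)] For each $j\in\cR_n$ there is $t_j\in[0,q_n)$ such that $H_nR^{t_j}Z_n(\xi)\subset K_{\xi_j}$ for all $n$-admissible $\xi$. Here $K_0,K_1$ are disjoint compact sets independent of $n$.
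\item[(P3)] $\cR_n\cap(\cR_n+s_n)=\varnothing$, \ $s_n\le3\ell_n^2$, \ $d_n\le3q_n$, \ and $\card\cR_n\ge q_n/2$.
\end{itemize}
The digits $\xi_j$, $j\in\cR_n$, can be prescribed freely. Hence the times $t_j$ in (P2) are distinct, and $\card\cR_n\le q_n$. Note also that $\Theta_n^{\beta_n}=L^{\beta_n}$ on $Z_n(\xi)$. Indeed, for $0\le t\le\beta_n$ the set $L^tZ_n(\xi)$ stays in the square where the two generators agree.

For $n=1$, take $F$ from Section~\ref{s:shear} with $m=2$. Put $N=q_1-1$ and $\phi_t=F^t\Theta_1^{\beta_1}$ for $1\le t\le N$. Set
\[
 d_1=3\beta_1+2N,\quad\tau_1=N,\quad s_1=1,\quad\cR_1=\{3\beta_1+2t+1\colon1\le t<N\}.
\]
For $\epsilon=0,1$, let $K_\epsilon$ be the union of the vertical circles which meet some $\Pi_w$ with $w\in X_2$ having first digit $\epsilon$. Lemma~\ref{l:model} and~\eqref{e:floor} give (P1) and (P2). Property (P3) is clear, with $\card\cR_1=q_1-2\ge3q_1/4$.

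\smallskip
\emph{Step 2: The next conjugacy.}
Suppose that stages $1,\dots,n$ are complete. Write $\ell=\ell_{n+1}$, $\beta=\beta_{n+1}$, $\Theta=\Theta_{n+1}$, and $s=s_n$. By~\eqref{e:sizes} and (P3),
\begin{equation}\label{e:negl}
 \beta_n+s\le\ell/100.
\end{equation}
Put
\[
 m=2(d_n-\beta),\qquad k=10^\ell,\qquad N=\big\lfloor\tfrac12(1-5/\ell_n)b_{n+1}\big\rfloor,\qquad P=3k+2N+4.
\]
We have $m\ge2$, since $d_n\ge q_n/2$ and $\beta<q_n/12$. Also $P+1\le(1-4/\ell_n)b_{n+1}$, so~\eqref{e:pass} holds for $0\le p\le P$.

Take $c,Y,S^t,V,F,\Pi_w$ from Section~\ref{s:shear} for the index $n+1$ and this $m$. Since $10^sY\le\lambda_{n+1}/4$, we have $\Theta^{-s}=L^{-s}$ on $[-Y,Y]^2$. For $g$ supported in that square write
\[
 \widetilde g=\Theta^{-s}g\Theta^s=L^{-s}gL^s.
\]

We define $\phi_t=g_t\circ\dots\circ g_1$ by specifying the steps $g_t$. Divide the times $1,\dots,Pq_n$ into $P$ \emph{passages} $(pq_n,(p+1)q_n]$, $0\le p<P$. Each passage has a \emph{middle step}, at time $pq_n+\tau_n$, and an \emph{end step}, at time $(p+1)q_n$. They are listed in order in the following table. All other $g_t$ are the identity.
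\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\text{passages}&\text{middle step}&\text{end step}&\phi_t\text{ after these passages}\\ \hline
k&\id&\Theta^{\beta/k}&\Theta^\beta\\
1&\id&S^{-c}&S^{-c}\Theta^\beta\\
N&V&S^{1-c}&S^{-c}F^N\Theta^\beta\\
1&\id&S^{c}&F^N\Theta^\beta\\
k&\id&\Theta^{-s/k}&\Theta^{-s}F^N\Theta^\beta\\
1&\id&\widetilde S^{-1}&\Theta^{-s}S^{-1}F^N\Theta^\beta\\
N&\widetilde V^{-1}&\widetilde S^{c-1}&\Theta^{-s}S^{-1}\Theta^\beta\\
1&\id&\widetilde S^{1}&\Theta^{\beta-s}\\
k&\id&\Theta^{(s-\beta)/k}&\id
\end{array}
\]
The last column follows from $F=S^1VS^{-c}$. In particular,
\begin{equation}\label{e:idle}
 \phi_t=\id\quad\text{for }(1-4/\ell_n)q_{n+1}\le t<q_{n+1}.
\end{equation}
Set
\begin{gather*}
 d_{n+1}=3\beta+mN,\qquad\tau_{n+1}=(k+N+2)q_n,\qquad s_{n+1}=m/2,\\
 \cB=\{j-2\beta-\sigma\colon j\in\cR_n,\ \sigma\in\{0,s\}\}\cap[1,\infty),\\
 \cR_{n+1}=\{3\beta+im+j'\colon0\le i<N,\ j'\in\cB\}.
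\end{gather*}
Since $d_n-2\beta\le m/2$, we have $\cB\subset[1,m/2]$.

\smallskip
\emph{Step 3: Verification of \textup{(P1)--(P3)}.}
For $t=\tau_{n+1}$ we have $\phi_t=F^N\Theta^\beta$. By~\eqref{e:pass} and~\eqref{e:base}, $H_n$ is the identity on $R^tQ_{n+1}$. So (P1) follows from~\eqref{e:floor} and Lemma~\ref{l:model}.

Let $w\in X_m$ and $\sigma\in\{0,s\}$. The rectangle $L^{-\sigma}\Pi_w\subset Q_{n+1}$ has width at most $10^{-2\beta-m}=10^{-2d_n}$. Its center has abscissa $10^{-2\beta-\sigma}w$, which is $n$-admissible because $2\beta\ge3\beta_n$. By~\eqref{e:pass},
\begin{equation}\label{e:inside}
 R^{pq_n}L^{-\sigma}\Pi_w\subset Z_n(10^{-2\beta-\sigma}w)\quad\text{for }0\le p\le P.
\end{equation}

Fix $0\le i<N$ and $\sigma\in\{0,s\}$. The third row of the table (for $\sigma=0$) or the seventh row (for $\sigma=s$) contains a passage $p$ such that
\[
 \phi_t\in\{\Theta^{-\sigma}S^{-c}F^i\Theta^\beta,\ \Theta^{-\sigma}VS^{-c}F^i\Theta^\beta\}\quad\text{for }pq_n\le t<(p+1)q_n.
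\]
By Lemma~\ref{l:model}, both maps send $Z_{n+1}(\xi)$ into $L^{-\sigma}\Pi_{w_i}$, for every $(n+1)$-admissible $\xi$. Let $j\in\cR_n$ satisfy $j'=j-2\beta-\sigma\ge1$. The $j$th digit of $10^{-2\beta-\sigma}w_i$ is $\epsilon=\xi_{3\beta+im+j'}$. By~\eqref{e:floor}, \eqref{e:inside}, and (P2) at stage $n$,
\[
 H_{n+1}R^{pq_n+t_j}Z_{n+1}(\xi)\subset H_nR^{t_j}Z_n(10^{-2\beta-\sigma}w_i)\subset K_\epsilon.
\]
The time $pq_n+t_j$ does not depend on $\xi$. This proves (P2).

As $\cB\subset[1,m/2]$, the sets $\cR_{n+1}$ and $\cR_{n+1}+m/2$ are disjoint. Moreover, $s_{n+1}\le d_n\le3\ell^2$ and $d_{n+1}\le2Nd_n\le3q_{n+1}$. Since $\cR_n$ and $\cR_n-s$ are disjoint,
\[
 \card\cB\ge2\card\cR_n-4\beta-s\ge2(\card\cR_n-3\beta).
\]
Using $2Nq_n/q_{n+1}\ge1-6/\ell_n$ and $\card\cR_n\le q_n$, we obtain
\[
 \frac{\card\cR_{n+1}}{q_{n+1}}\ge\frac{2Nq_n}{q_{n+1}}\cdot\frac{\card\cR_n-3\beta}{q_n}
 \ge\frac{\card\cR_n}{q_n}-\frac6{\ell_n}-\frac{3\beta_{n+1}}{q_n}.
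\]
Summing these inequalities over the stages so far and using~\eqref{e:sum} gives $\card\cR_{n+1}\ge q_{n+1}/2$. This proves (P3) and completes the induction.

\smallskip
\emph{Step 4: Convergence.}
Keep the notation of Step 2. The map $h_{n+1}Rh_{n+1}^{-1}R^{-1}$ equals $R^tg_tR^{-t}$ on $R^tQ_{n+1}$, for $1\le t\le Pq_n$, and is the identity elsewhere. In particular it commutes with $W_{n+1}$. Therefore $f_{n+1}=G\circ f_n$, where
\[
 G=H_n\,(h_{n+1}Rh_{n+1}^{-1}R^{-1})\,(W_{n+1}RW_{n+1}^{-1}R^{-1})\,H_n^{-1}.
\]
So $G$ is a product of disjointly supported pieces. One comes from $W_{n+1}$ and the others from the steps $g_t$. By~\eqref{e:pass} and~\eqref{e:base}, conjugation by $H_n$ affects only the middle steps. The pieces coming from $W_{n+1}$ and from $\Theta$ thus satisfy the derivative bounds in~\eqref{e:slow}, with $\ell$ in place of $\ell_n$.

Every other piece has the form $\Lambda\Psi^\vartheta\Lambda^{-1}$, where $\lvert\vartheta\rvert\le10^{4\ell-\beta}$ and $\Lambda$ is an affine embedding of $[-2/5,2/5]^2$. For an end step, $d\Lambda=L^{-\sigma}\Lambda_*$ with $\sigma\in\{0,s\}$. A middle step at time $t$ gives one piece for each $w\in X_m$, with $\Lambda=H_nR^tL^{-\sigma}\Lambda_w$. By~\eqref{e:inside} and (P1), this map is affine and
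\[
 d\Lambda=U_nL^{d_n-\sigma}\diag(10^{-2d_n},Y)=10^{-d_n}\,U_nL^{-\sigma}\diag(1,Y).
\]
In both cases~\eqref{e:negl} gives
\[
 \lVert d\Lambda\rVert\,\lVert d\Lambda^{-1}\rVert\le10^{5\ell},\qquad\lVert d\Lambda^{-1}\rVert\le10^{d_n+5\ell}.
\]
Both $\lVert d\Psi^\vartheta-\id\rVert$ and $\lVert d^2\Psi^\vartheta\rVert$ are at most $C\lvert\vartheta\rvert$. Since $\beta\ge20\ell$, on these pieces
\[
 \lVert dG-\id\rVert\le C10^{9\ell-\beta}\le10^{-\beta/2},\qquad\lVert d^2G\rVert\le C10^{14\ell-\beta+d_n}\le10^{3q_n}.
\]

Collecting the two kinds of pieces, and using $\sqrt{10}>e$, we can write $dG=\id+B'+B''$ with
\[
 \lVert B'\rVert\le e^{-\beta},\quad\Lip B'\le10^{3q_n},\qquad\lVert B''\rVert\le e^{-\ell},\quad\Lip B''\le10^{3\ell}.
\]
Now
\begin{equation}\label{e:chain}
 df_{n+1}=(\id+B'\circ f_n+B''\circ f_n)\,df_n,
\end{equation}
so $\sup\lVert df_n\rVert$ is bounded in $n$. As $10^3<e^7$, for all large $n$ we get $\Lip(B'\circ f_n)\le e^{7q_n}$ and $\Lip(B''\circ f_n)\le e^{7\ell}$. Lemma~\ref{l:interp}, the definition of $\beta_{n+1}$, and~\eqref{e:astar} then give, for large $n$,
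\begin{align*}
 \lVert B'\circ f_n\rVert_a&\le3e^{a^*(28q_n)-\beta}+e^{-7q_n}\le4e^{-20\ell},\\
 \lVert B''\circ f_n\rVert_a&\le3e^{a^*(28\ell)-\ell}+e^{-7\ell}\le4e^{-\ell/2}.
\end{align*}
These bounds are summable in $n$. By~\eqref{e:chain}, $df_n$ converges in the norm $\lVert\cdot\rVert_a$. Since $G$ has fixed points, its $C^0$ distance to the identity is at most $C\sup\lVert dG-\id\rVert$. Hence $f_n$ converges in $C^1$ to a map $f$ with $\lVert df\rVert_a<\infty$. This map has Jacobian $1$ and is homotopic to the identity. It is therefore an area-preserving diffeomorphism of class $C^{1+a(\cdot)}$.

\smallskip
\emph{Step 5: Entropy.}
By~\eqref{e:base}, $f_n^t=H_nR^t$ on $Z_n(\xi)$. By (P2) and (P3), there are at least $q_n/2$ times in $[0,q_n)$ at which the visits of an $f_n$-orbit to $K_0$ or $K_1$ can be prescribed freely.

Fix $l\ge1$ and let $q_n\ge l$. Cover $[0,q_n)$ by at most $2q_n/l$ intervals of length $l$. One of them contains at least $l/4$ of these times. So there are $\lceil2^{l/4}\rceil$ points such that the $f_n$-orbits of any two are at distance at least $d(K_0,K_1)$ at some time in $[0,l)$. Letting $n\to\infty$ and using compactness, we find that the same holds for $f$. Hence $h(f)\ge\frac14\log2$.

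\smallskip
\emph{Step 6: Minimality.}
Let $\pi_n\colon\bT^2\to\bT$ be the second coordinate of $H_n^{-1}$. Then $d(\pi_{n+1},\pi_n)\le\lambda_{n+1}$. So $\pi_n$ converges uniformly to a map $\pi$ with
\[
 d(\pi,\pi_n)\le2\lambda_{n+1},\qquad\pi\circ f=\pi+\omega.
\]
Let $y_*$ be the common point of the arcs $I_n$. It lies in every $J_n$, at distance at least $2\lambda_n/\ell_n>2\lambda_{n+1}$ from $\partial I_n$. If $\pi(z)=y_*$, it follows that $H_n^{-1}z\in\bT\times I_n$, and so $z\in\bT\times I_n$ by~\eqref{e:base}. Thus
\begin{equation}\label{e:fiber}
 \pi^{-1}(y_*)\subset\bT\times\{y_*\}.
\end{equation}

Let $K$ be a nonempty compact set with $f(K)=K$. Then $\pi(K)=\bT$, so $K$ contains a point $z=(x,y_*)$. This point is fixed by every $H_n$. We follow its backward orbit. Fix $n$ and let
\[
 1\le i\le\frac{2\lambda_n}{\ell_n\lambda_{n+1}},\qquad t=iq_n.
\]
Then $y_*-t\omega=y_*-i\eta_n\in I_n$. For every $n'>n$ we have $t\le3q_{n+1}/\ell_n\le3q_{n'}/\ell_{n'-1}$ and
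\[
 y_*-t\omega=(y_*-\eta_{n'})+(q_{n'}-t)\omega\in I_{n'}(3)+(q_{n'}-t)\omega.
\]
So $W_{n'}$ fixes $R^{-t}z$, and by~\eqref{e:idle} so does $h_{n'}$. Consequently
\[
 f^{-t}z=\lim_{n'\to\infty}H_{n'}R^{-t}z=H_nR^{-t}z=\big(x+u_n(y_*-i\eta_n),\ y_*-i\eta_n\big).
\]
By the position of $I_{n+1}$ in $J_n$, the points $y_*-i\eta_n$ cross a whole component of $I_n(1)\setminus I_n(2)$, in steps of length $\lambda_{n+1}$. The values of $u_n$ at these points are therefore $10^{-10\ell_n}$-dense in $[0,1]$. Letting $n\to\infty$ gives $K\supset\bT\times\{y_*\}$. By~\eqref{e:fiber} and invariance, $K$ contains $\pi^{-1}(y_*+t\omega)$ for every $t\in\bZ$.

Suppose that some open disc is disjoint from $K$. Its image under $\pi$ is connected and misses a dense subset of $\bT$, so it is a single point. The iterates of the disc are then pairwise disjoint, which is impossible because $f$ preserves area. Hence $K=\bT^2$, and $f$ is minimal.
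\end{proof}

\begin{proof}[Proof of the Corollary]
Ruelle's inequality~\cite{Rue} states that, for a $C^1$ map, the entropy of an ergodic measure is at most the sum of its positive exponents. Applied to a surface diffeomorphism and its inverse, it shows that every ergodic measure of positive entropy is hyperbolic.

Assume (D). Statement 1 is Theorem~\ref{t:1}. On a surface, the variational principle and Theorem~\ref{t:1} show that a positive topological entropy is the supremum of the entropies of horseshoes. Horseshoes contain periodic points and persist under $C^1$ perturbations. This gives 2 and 3.

Assume (C). The map $f$ of Theorem~\ref{t:2} violates 2 and 3. It has a hyperbolic ergodic measure $\mu$ of positive entropy and no periodic point, so 1 fails for $k=2$. For $k\ge3$, take the product of $f$ with a smooth diffeomorphism of the $(k-2)$-sphere having a hyperbolic attracting fixed point $o$. The product has no periodic point, while $\mu\times\delta_o$ is hyperbolic and has positive entropy.
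\end{proof}

\begin{remark*}
If the maps $W_n$ are omitted, Steps 1--5 and the construction of $\pi$ are unchanged, and $f=R$ outside a narrow vertical annulus. Embed this annulus in a closed surface and join $f$ to the identity by integrable twist maps. Under (C), this gives on every closed surface a diffeomorphism of class $C^{1+a(\cdot)}$ with positive entropy and no hyperbolic periodic point.
\end{remark*}

\end{document}
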